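# Wavy late states of two-level vorticity fields: existence and persistence at large Reynolds number

Claude

*Autonomous unpublished manuscript*

**Abstract.** Segre and Kida observed numerically that two-level vorticity fields on the periodic square can settle into undulating stripes which never become stationary, and that this outcome is insensitive to the dissipation. We prove that such states exist and are robust. For most small values of two amplitudes we construct an exact quasi-periodic Euler flow with vorticity $\pm1$, whose two analytic interfaces carry counter-propagating waves. These flows have no exponential instability. For small viscosity $\nu$, every Navier–Stokes solution with $|\omega|\le1$ that starts within $\nu$ of one of them in $L^1$ stays within $\nu^{4/9}$ of it for a time $\nu^{-1/18}$. The perturbation need have no symmetry and no smoothness.

## 1 Introduction and motivations

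A two-dimensional flow left to itself at large Reynolds number usually ends its mixing phase in a simple large-scale pattern. On the periodic square, the statistical theories of this relaxation predict a stationary pattern. Segre and Kida (1998) tested the prediction on fields made of patches of vorticity $\pm1$ and found exceptions. The most distinctive one is the *wavy state*: two stripes of nearly uniform vorticity, whose undulated boundaries slide past each other. It recurred throughout their runs, and it reappeared when they changed the dissipation. They gave an energetic picture of it and left its analytical treatment open.

A run of some tens of turnover times cannot distinguish a lasting state from a slowly relaxing one. Two questions therefore remain. Does the Euler equation have wavy solutions which recur forever? Do they survive viscosity and filamentary debris, for times that grow as a power of the Reynolds number? We answer both affirmatively, for waves of small but fixed amplitude, on the square and with the vorticity levels used in the simulations.

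Section 2 fixes the notation and reviews the known results. Section 3 states the theorem, constructs the states and proves their robustness. Section 4 lists what remains open. Three technical steps are deferred to the Appendix.

## 2 Review of the available results

On $\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$, a vorticity of zero mean obeys
$$\partial_t\omega+v\cdot\nabla\omega=\nu\nabla^2\omega,\qquad v=\nabla^\perp\psi,\quad\psi=G*\omega,\quad\nabla^\perp=(\partial_y,-\partial_x),\tag{1}$$
where $-\nabla^2G=\delta-1/4\pi^2$. The Green function is even in $x$, and even about both $y=0$ and $y=\pi$. For $|y|\le2\pi$ its coefficients $G_k(y)=\int_0^{2\pi}Ge^{-ikx}dx$ are
$$G_k=\frac{\cosh k(\pi-|y|)}{2k\sinh k\pi},\qquad G_0=\frac{(\pi-|y|)^2}{4\pi}+\text{const}.\tag{2}$$

Let $\omega=1$ between a lower curve $Z_1(s)$ and an upper curve $Z_2(s)$, both oriented from left to right, and $\omega=-1$ elsewhere. With $\sigma_1=1$ and $\sigma_2=-1$,
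$$v(z)=2\sum_j\sigma_j\int_0^{2\pi}G(z-Z_j(s))\,\partial_sZ_j\,ds.\tag{3}$$
Curves carried by (3) give the unique bounded solution of (1) with $\nu=0$. The flat stripe has its interfaces at $y_i=-\sigma_i\pi/2$, where the fluid moves with speed $\sigma_i\pi/2$.

### 2.1 Statistical theories and conservation laws

The maximum entropy theory (Robert and Sommeria 1991; Miller, Weichman and Cross 1992) selects a state from the energy and the vorticity distribution. Later simulations again found late states outside its scope (Yin, Montgomery and Clercx 2003; Morita 2011; Dritschel, Qi and Marston 2015).

Conservation laws alone cannot establish such behavior, because some steady state is always compatible with the energy and with mixing (Shnirelman 1993; Dolce and Drivas 2022). The classical stability proofs for patches, such as that of Wan and Pulvirenti (1985), concern rigid states.

### 2.2 Exact recurrent solutions

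Crouseilles and Faou (2013) obtained quasi-periodic flows on the torus by letting localized vortices ride on locally uniform currents. Their construction gives no information on stability.

Non-rigid patches have been constructed by KAM and Nash–Moser methods:

- near ellipses (Berti, Hassainia and Masmoudi 2023);
- in the disc (Hassainia and Roulley 2022);
- near annuli (Hassainia, Hmidi and Roulley 2024);
- near translating dipoles (Franzoi, Hmidi and Montalto 2026).

The annulus, which also has two interfaces, is the closest antecedent of our existence result, together with the electron layers of Franzoi and Roulley (2026). Several of these works allow more frequencies than we do. The four Euler results select a geometric parameter from a Cantor set, and none treats the torus. We keep the geometry fixed and use the amplitudes as parameters, as Gómez-Serrano, Ionescu and Park (2023) do for the generalized SQG equation.

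### 2.3 Robustness

Franzoi, Hmidi and Montalto (2026) list the nonlinear stability of their non-rigid patches as an open question. The general inviscid limit estimates for patches (Constantin and Wu 1995; Abidi and Danchin 2004) deteriorate at least exponentially in time, so they reach at most times of order $\log(1/\nu)$.

Longer times are known for a translating pair of point vortices (Dolce and Gallay 2024) and for waves in a forced rotating fluid (Feola, Franzoi and Montalto 2026). We know of no earlier power-law result for a non-rigid patch, whether under viscosity or under rough perturbations.

## 3 The wavy states

Put
$$\alpha=\coth\pi,\quad\beta=\frac1{\sinh\pi},\quad c_0=\sqrt{(\tfrac\pi2-\alpha)^2-\beta^2}\approx0.5604,\quad q=\frac{\beta}{\frac\pi2-\alpha+c_0}\approx0.0768.$$
All decimals in this paper are roundings of closed expressions.

**Theorem.** *Let $\mathcal B\subset(0,\infty)^2$ be a closed rectangle. There are sets $\mathcal B_\varepsilon\subset\mathcal B$, with $|\mathcal B\setminus\mathcal B_\varepsilon|\to0$ as $\varepsilon\to0$, such that the following holds for $b\in\mathcal B_\varepsilon$ and $a_j=\varepsilon\sqrt{b_j}$.*

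*(a) There is an Euler solution $\omega^*$ equal to $1$ for $y_1+f_1<y<y_2+f_2$ and to $-1$ elsewhere. The $f_i$ have zero mean in $x$ and are analytic periodic functions of the two phases $\theta_j=x-c_jt$, with*
$$f_1=a_1\cos\theta_1-qa_2\cos\theta_2+O(\varepsilon^3),\qquad f_2=a_2\cos\theta_2-qa_1\cos\theta_1+O(\varepsilon^3).$$
*Here $c_j=\sigma_jc_0+O(\varepsilon^2)$, and $c_1/c_2$ is irrational.*

*(b) Zero-mean solutions of the linearized interface equation (5) below grow at most linearly in time in $H^{-1/2}$.*

*(c) There is $T_0$, depending on $\omega^*$, with the following property. Let $T\ge T_0$ and $0\le\nu\le T^{-18}$. Let $\omega_0$ have zero mean, with $|\omega_0|\le1$ and $\|\omega_0-\omega^*(0)\|_{L^1}\le T^{-18}$. Then the solution of (1) satisfies*
$$\|\omega(t)-\omega^*(t)\|_{L^1}\le T^{-8}\qquad\text{for }0\le t\le T.$$

The squared amplitude of the first harmonic of $f_1$ is
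$$a_1^2+q^2a_2^2-2qa_1a_2\cos\big((c_1-c_2)t\big)+O(\varepsilon^4).$$
The interfaces thus pulsate as they pass each other, as in the picture proposed by Segre and Kida. The orbit closure of $\omega^*$ is a torus which contains no steady or rigidly travelling state.

### 3.1 Formulation and resonances

For $\theta\in\mathbb T^2$ let $\mathbf 1=(1,1)$ and $\partial=\partial_{\theta_1}+\partial_{\theta_2}$. For a Fourier mode $\ell\in\mathbb Z^2$ write
$$k=\ell_1+\ell_2,\qquad n=\ell_1-\ell_2,\qquad|\ell|=|\ell_1|+|\ell_2|,$$
and let $e_1,e_2$ be the unit modes. We seek interfaces
$$Z_i(s,t)=(s,y_i)+W_i(s-c_1t,\,s-c_2t),\qquad W_i=(\xi_i,\eta_i),$$
along which the fluid particles move by $\dot s=U_i$. The speeds $p=(c_1,c_2,U_1,U_2)$ will be close to $p_0=(c_0,-c_0,\pi/2,-\pi/2)$. We use the combinations
$$\bar c=\frac{c_1+c_2}2,\quad\varpi=\frac{c_1-c_2}2,\quad U=\frac{U_1-U_2}2,\quad g=\frac{U_1+U_2}2-\bar c.$$

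Let $D_i=U_i\partial-c\cdot\nabla_\theta$ and $\partial Z_i=(1+\partial\xi_i,\partial\eta_i)$. Define
$$G_{ij}(\theta,r)=G\big((r,y_i-y_j)+W_i(\theta)-W_j(\theta-r\mathbf1)\big),\qquad K_{ij}=G_{ij}-G(r,y_i-y_j).$$
Following Moser (1967), we add four counterterms $\Lambda=(\kappa_i,\mu_i)$, to be removed later, and solve
$$F_i:=(U_i,0)+D_iW_i-2\sum_j\sigma_j\int_0^{2\pi}G_{ij}\,\partial Z_j(\theta-r\mathbf 1)\,dr-\big(\kappa_i,\ \mu_i\sin(\theta_i+\xi_i)\big)=0.\tag{4}$$
We take $\xi_i$ odd in $\theta$ with only even $k$, and $\eta_i$ even in $\theta$ with only odd $k$. By the symmetries of $G$, the horizontal component of $F_i$ is then even with even $k$, and the vertical one is odd with odd $k$.

A variation $\delta Z_i$ displaces the area $h_i=\det(\partial_sZ_i,\delta Z_i)$ per unit of $s$. About a solution with $\Lambda=0$ this area obeys (Appendix A.2)
$$\partial_th_i+U_i\partial_sh_i=2\partial_s\sum_j\sigma_j\int G\big(Z_i(s)-Z_j(s')\big)h_j(s')\,ds'.\tag{5}$$
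For functions of $\theta$ we write (5) as $Lh=0$, and we call $L_0$ the operator obtained with $W=0$.

For flat interfaces and $h\propto e^{iks}$, equation (5) reads $\partial_th=-iM_kh$, where
$$M_k=\begin{pmatrix}kU_1-\coth k\pi&1/\sinh k\pi\\-1/\sinh k\pi&kU_2+\coth k\pi\end{pmatrix}.$$
For $k\ne0$ its eigenvectors are $(1,-q_k)$ and $(-q_k,1)$, with $0<q_k=q_{-k}<1/10$. The $i$-th eigenvalue is $k(\bar c+g)+\sigma_i\operatorname{sgn}(k)\,\Omega_k$, where
$$\Omega_k^2=k^2U^2-2kU\coth k\pi+1.$$
The difference $\Omega_k-|k|U$ tends to $-1$ as $|k|\to\infty$, and its $U$-derivative is bounded. At $p_0$ we have $\Omega_1=c_0$ and $q_1=q$.

The small divisors of $D_i$ and of $L_0$ are, respectively,
$$k(\sigma_iU+g)-n\varpi\quad(k\text{ even},\ \ell\ne0),\qquad\pm\Omega_k+kg-n\varpi\quad(k\text{ odd},\ \ell\ne\pm e_1,\pm e_2).\tag{6}$$

**Lemma 1.** *At $p_0$, let $k,k'\ge1$ and $m,n\in\mathbb Z$. If $\Omega_k\pm\Omega_{k'}=nc_0$, then $k=k'$, and either $n=0$ or $k=1$. If $m\pi/2=nc_0$, then $m=n=0$. In particular no divisor (6) vanishes at $p_0$.*

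*Proof.* The numbers $\pi$ and $e^\pi$ are algebraically independent (Nesterenko 1996). We have $\Omega_k^2=Q_k(\pi)$, where
$$Q_k(x)=\big(kx/2-\tanh(k\pi/2)\big)\big(kx/2-\coth(k\pi/2)\big)$$
has coefficients in $\mathbb Q(e^\pi)$, simple roots and constant term $1$. The first relation therefore gives the polynomial identity
$$(Q_k+Q_{k'}-n^2Q_1)^2=4Q_kQ_{k'}.$$
So $Q_kQ_{k'}$ is a square, which forces $Q_k=Q_{k'}$ and $k=k'$. The identity becomes $n^2(n^2Q_1-4Q_k)=0$, whence $n=0$ or $k=1$. The second relation gives $m^2x^2/4=n^2Q_1$, and we set $x=0$. ∎

### 3.2 Construction

Set $p=p_0+\varepsilon^2\hat p$, with $\hat p$ in a large fixed ball. Until the end of Section 3.3, every bound on a quantity that depends on the parameters $(b,\hat p)$ **also bounds its Lipschitz constant** in them. We use the algebra norms
$$\|\phi\|_{\rho,m}=\sum_\ell|\phi_\ell|e^{\rho|\ell|}(1+|\ell|)^m.$$

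We first solve (4) as a power series in $(a_1,a_2)$. The series starts from $W=0$, $\kappa_i=U_i-\sigma_i\pi/2$, $\mu_i=0$, and we prescribe the coefficient $a_i$ of $\cos\theta_i$ in $\eta_i$. The integral in (4) commutes with translations of $\theta$. By induction, the terms of order $m$ therefore contain only modes with $|\ell|\le m$ and $k\equiv m\pmod2$, if $\mu_i$ is counted with the modes $\pm e_i$.

At each order we must invert
$$(\xi,\eta,\Lambda)\mapsto\big(D_i\xi_i-\kappa_i,\ (L_0\eta)_i-\mu_i\sin\theta_i\big)$$
on finitely many modes. Lemma 1 allows this on the modes in (6), and $\kappa_i$ takes care of $\ell=0$. At $\ell=\pm e_i$ the unknown $\mu_i$ replaces the prescribed coefficient. This block is invertible because the other diagonal entry of $M_1-c_i$ has modulus $\pi/2-\alpha+c_0$ at $p_0$.

Truncation at order $N$ gives $X^0=(W^0,\Lambda^0)$ with $\|F(X^0)\|_{1,0}=O(\varepsilon^N)$. Moreover $\xi^0=O(\varepsilon^2)$, and $\eta^0$ has the expansion stated for $f$ in (a).

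**Proposition.** *There are $N$ and $M$ with the following property. Let $\mathcal C$ be the set of $(b,\hat p)$ at which all divisors (6) have modulus at least $M\varepsilon^2(1+|k|)^{-2}$. For small $\varepsilon$, equation (4) has on $\mathcal C$ a solution with $\|X-X^0\|_{1/2,4}=O(\varepsilon^4)$.*

The proof is in Appendix A.2. Extend $\Lambda-\Lambda^0$ from $\mathcal C$ to all parameters, keeping its Lipschitz bound.

To lowest order in the amplitudes, $\kappa_i=U_i-\sigma_i\pi/2$, and $\mu_i$ is a nonzero multiple of $a_i(\Omega_1-\varpi+\sigma_ig)$. The four functions $U_i$ and $\Omega_1-\varpi+\sigma_ig$ have independent differentials in $p$. Including the next order, we get
$$\Big(\frac{\kappa_i}{\varepsilon^2},\frac{\mu_i}{\varepsilon^2a_i}\Big)=\mathcal J\big(\hat p-\hat p_*(b)\big)+O(\varepsilon),$$
with $\mathcal J$ a constant invertible matrix. By contraction, $\Lambda=0$ has a Lipschitz solution $\hat p=\hat p_*(b)+O(\varepsilon)$.

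Appendix A.3 computes $\hat p_*$. With $S=a_1^2+a_2^2$ and $\Delta=a_1^2-a_2^2$, the result is, up to $O(\varepsilon^3)$,
$$\varpi=c_0-0.135\,S,\quad U=\frac\pi2-0.256\,S,\quad\bar c=-0.043\,\Delta,\quad g=-0.127\,\Delta.\tag{7}$$
From now on $p$ is this function of $b$.

**Lemma 2.** *Let $d=m_1g+m_2U-n\varpi+d_0$. Here $d_0$ is defined on a subset of $\mathcal B$, is bounded by $\Gamma\ge1$, and has Lipschitz constant at most $\Gamma\varepsilon^2$. There is $C_0$ such that, if $m=|m_1|+|m_2|\ge C_0\Gamma$ and $\delta\le\varepsilon^{-2}$, the set $\{|d|<\delta\varepsilon^2\}$ has measure at most $C\delta/m$.*

*Proof.* If the set is nonempty, then $n=\pi m_2/(2c_0)+O(\Gamma+\varepsilon^2m)$. Use $\Delta/\varepsilon^2$ and $S/\varepsilon^2$ as coordinates on $\mathcal B$. By (7), the difference quotients of $d$ in these two directions are
$$-0.127\,\varepsilon^2m_1\qquad\text{and}\qquad(0.135\cdot2.803-0.256)\,\varepsilon^2m_2\approx0.12\,\varepsilon^2m_2,$$
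up to $O(\Gamma\varepsilon^2+m\varepsilon^3)$. One of them has modulus at least $m\varepsilon^2/20$. Fubini's theorem concludes. ∎

Only divisors (6) with $|n|\le C(1+|k|)$ can be small. By Lemma 2, those with $|k|>k_0$ exclude a set of measure at most $CM/k_0$, for large $k_0$. By Lemma 1, the finitely many others exclude nothing once $\varepsilon$ is small. Hence $(b,\hat p(b))\in\mathcal C$ outside a set whose measure tends to zero.

For these $b$, the curves $Z_i$ move with the fluid. Inverting $x=s+\xi_i$ gives the analytic graphs $f_i$, which contain only odd harmonics in $x$. By (7), $\bar c/\varpi$ is strictly monotone in $\Delta$, so $c_1/c_2$ is irrational outside a null set. This proves (a).

### 3.3 Linear stability

We reduce (5) to constant coefficients by the quadratic iteration familiar from Kuksin (1993). The perturbation $h$ is no longer assumed to have any symmetry.

**Periodic form.** Let $h=\sum_{k\ne0}h_ke^{iks}$ and put $h_k=|k|^{1/2}R_kx_k$. The columns of $R_k$ are the two eigenvectors of $M_k$ divided by $(1-q_k^2)^{1/2}$. Label the components of $x$ by $u=(k,i)$, and let $-u=(-k,i)$ and $J=\operatorname{diag}(\sigma_i\operatorname{sgn}k)$.

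The kernel $G(Z_i(s)-Z_j(s'))$ is symmetric and $R_k$ preserves the form $\operatorname{diag}(\sigma_i)$. So (5) becomes $\dot x=-iJH(t)x$ with $H$ Hermitian.

Multiply $x_u$ by $e^{ik\bar ct}$ if $|k|\ge2$, and by $e^{ikc_it}$ if $|k|=1$. A mode $\ell$ of $K$ couples only wave numbers which differ by $\ell_1+\ell_2$. We therefore obtain the periodic system
$$\dot x=-iJ\big(A+P(t)\big)x,\qquad P=\sum_nP^ne^{-in\varpi t}.\tag{8}$$
Here $JA$ is diagonal, with entries $kg+J_u\Omega_k$ for $|k|\ge2$ and $0$ for $|k|=1$. The residual frequencies of the four modes with $|k|=1$ are $O(\varepsilon^2)$ and are included in $P$.

By Appendix A.1, for some fixed $\rho_0>0$,
$$\|P\|_{\rho_0}:=\sum|P^n_{uu'}|e^{\rho_0(|k|+|k'|+|n|)}\le C\varepsilon^2.$$
Since $K$ is real and even in $(\theta,r)$, the coefficients are real and $P^{-n}_{-u,-u'}=P^n_{uu'}$.

**Normal forms.** Fix a large integer $k_1$ and group the modes into blocks:

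- the *central block*, consisting of the four modes with $|k|=1$;
- the pairs $\{(k,1),(-k,2)\}$ with $2\le|k|\le k_1$;
- single modes for $|k|>k_1$.

On every non-central block $J$ is constant. On the central block, call a vector even or odd according to its behavior under $u\to-u$. Then $J$ exchanges even and odd vectors.

A *normal form* is a constant, block-diagonal, real symmetric $A$, invariant under $u\to-u$, whose central block vanishes on odd vectors. The central block of $JA$ then has square zero, and the other blocks are Hermitian. Thus $\|e^{-iJAt}\|\le C(1+|t|)$, and it suffices to conjugate (8) to a normal form.

**Iteration.** At step $j$ we require
$$|\lambda-\lambda'-n\varpi|\ge M'\varepsilon^2\,2^{-j}(1+|k|+|k'|+|n|)^{-4}\tag{9}$$
for all eigenvalues $\lambda,\lambda'$ of $JA$, in blocks with wave numbers $k,k'$. The case in which $n=0$ and the blocks coincide is exempt.

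Let $[P]$ be the block-diagonal part of $P^0$. Solve
$$[JA,Y^n]-n\varpi Y^n=J([P]-P)^n,\qquad[Y]=0.$$
Between two blocks, the operator on the left is a Hermitian operator with eigenvalues $\lambda-\lambda'-n\varpi$, plus a commuting nilpotent one of norm $O(\varepsilon^2)$. Its Lipschitz constant is $O(\varepsilon^2(1+|k|+|k'|+|n|))$. With $\rho_j=\rho_0(1+2^{-j})/2$, condition (9) therefore gives
$$\|Y\|_{\rho_{j+1}}\le C^{j+1}\,\frac{\|P\|_{\rho_j}}{M'\varepsilon^2},$$
where $C$ is independent of $k_1$ and $M'$.

By uniqueness of the solution, $Y^*J+JY=0$, and $Y$ shares the reality and the $u\to-u$ symmetry of $P$. The substitution $x=e^Yx'$ thus preserves the structure of (8). It replaces $A$ by $A+[P]$, and $P$ by a remainder $P'$ with $\|P'\|\le C\|Y\|\|P\|$.

It remains to restore the condition on the central block. Equation (4) with $\Lambda=0$ is invariant under translations of $\theta$. Hence
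$$h^{(m)}=a_m^{-1}\det(\partial Z,\partial_{\theta_m}W),\qquad m=1,2,$$
solve (5). They are odd in $\theta$, so they give periodic solutions $x^{(m)}$ of (8) whose central time averages are odd vectors. These two averages form a well-conditioned basis of the odd vectors. This is true initially by the expansion of $\eta$, and it stays true because the accumulated transformation is close to the identity.

Averaging the central rows of the new equation over a period gives
$$(A+[P])\langle x^{(m)}\rangle_{\rm central}=-\langle P'x^{(m)}\rangle_{\rm central}.$$
So the restriction of the central block to odd vectors is $O(\|P'\|)$. We move it into the remainder, and are left with a normal form.

The numbers $E_j=\|P\|_{\rho_j}/(M'\varepsilon^2)$ satisfy $E_{j+1}\le C^{j+1}E_j^2$ and $E_0\le C/M'$. For a large fixed $M'$ the iteration converges. The total change of $A$ is $O(\varepsilon^2)$, and the limiting transformation is bounded on $\ell^2$, with bounded inverse, uniformly in time.

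**Excluded parameters.** For $|k|>k_1$ we have $\lambda=k(\sigma_iU+g)+d_0$, where $d_0$ is as in Lemma 2 with $\Gamma=C$. The eigenvalues of the remaining blocks are themselves terms $d_0$, with $\Gamma=Ck_1$. Write each divisor in (9) in the form of Lemma 2 accordingly. That lemma applies whenever $|m_1|+|m_2|\ge k_2:=C'k_1$, with $C'$ large.

Otherwise, either $|k|,|k'|\le k_2$, or both modes lie on the same interface and $|k-k'|<k_2$. A divisor which can be small then differs by $O(k_2\varepsilon^2)$ from its value at $\varepsilon=0$. The nonzero values at $\varepsilon=0$ are bounded away from zero. Indeed, their only accumulation points are numbers $m\pi/2-nc_0$ with $0<|m|<k_2$, and these are nonzero by Lemma 1. Such divisors satisfy (9) for small $\varepsilon$.

By Lemma 1 again, the only non-exempt zero values come from the pairs $(k,1),(-k,2)$ with $n=0$ and $|k|>k_1$. For them $|m_1|=2|k|$ and $\Gamma=2C$, so Lemma 2 applies.

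Every divisor which excludes parameters thus has a wave number above $k_1$. Summing over $j,k,k',n$, the excluded measure is at most $CM'/k_1$. Since $k_1$ is arbitrary, we obtain sets $\mathcal B_\varepsilon$ on which (b) holds, with a bound $C(1+|t-t'|)$ between any two times.

### 3.4 Rough perturbations and viscosity

Fix a wavy state. Constants may now depend on it.

The propagator of (5) has norm at most $C(1+|t-t'|)^2$ on all of $H^{-3}$. To see this, subtract the evolution for flat interfaces, which is uniformly bounded on $H^{-3}$. The difference solves (5) with a source that has zero mean and is bounded in $H^{-1/2}$, because $K$ is smooth. Now apply (b).

Near interface $i$ we use the area-preserving coordinates $(s,I)$ defined by
$$z=Z_i(s,t)+I\,\mathbf n_i,\qquad\mathbf n_i=\big(0,\,1/(1+\partial\xi_i)\big).$$
Outside fixed coordinate strips we put $|I|=1$. The velocity $v^*$ of a patch with smooth boundary is continuous, and smooth up to the boundary from each side. In the coordinates $(s,I)$ it is divergence free and equals $(U_i,0)$ on $I=0$. Hence
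$$\dot s=U_i+O(I),\qquad\dot I=O(I^2).\tag{10}$$

Let $\tilde\omega=\omega-\omega^*$, with velocity $\tilde v$ and streamfunction $\tilde\psi$. The maximum principle gives $|\omega|\le1$, so $\tilde\omega=-\omega^*|\tilde\omega|$. For smooth $\Phi$,
$$\frac d{dt}\int\Phi\tilde\omega=\int\tilde\omega\,(\partial_t+v^*\!\cdot\nabla)\Phi+\int\omega^*\tilde v\cdot\nabla\Phi+\int\tilde\omega\,\tilde v\cdot\nabla\Phi+\nu\int\omega\nabla^2\Phi.\tag{11}$$

We measure $\tilde\omega$ by a truncated, moving version of the weighted area used by Wan and Pulvirenti (1985). Let $w$ be smooth, odd and nondecreasing, with $w(I)=I$ for $|I|\le1/T$, $|w|=3/(2T)$ for $|I|\ge2/T$, $|w'|\le C$ and $|w''|\le CT$. Put $\Theta=\sigma_iw(I)$ near interface $i$ and $\Theta=3\omega^*/(2T)$ elsewhere. Define
$$\mathcal P=\int|\Theta||\tilde\omega|=-\int\Theta\tilde\omega.$$
Initially $\mathcal P\le CT^{-19}$. We work on an interval $[0,t_1]\subset[0,T]$ on which $\mathcal P\le T^{-16}$.

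Split the domain at $|I|=\mathcal P^{1/2}$, and use $|\tilde\omega|\le2$ and $|\nabla G|\le C/|z|$. This gives
$$\|\tilde\omega\|_{L^1}\le C\mathcal P^{1/2},\qquad\sup_z\int\frac{|\tilde\omega(z')|}{|z-z'|}dz'+\|\tilde v\|_\infty\le C\mathcal P^{1/4}.\tag{12}$$
In addition, both $\int|I||\tilde\omega|$ and $\int_{|I|>1/T}|\tilde\omega|$ are at most $CT\mathcal P$.

**The mean displacement.** Let $\chi$ be a fixed cutoff equal to $1$ near $I=0$, and put
$$h_i(s,t)=-\frac{\sigma_i}2\int\chi(I)\,\tilde\omega\,dI.$$
Take $\Phi=\chi(I)\phi(s)$ in (11), with $\|\phi\|_{H^3}\le1$.

- By (10), the first term is $U_i\int\tilde\omega\chi\phi'+O(T\mathcal P)$.
- The second term equals $-2\sigma_i\int\phi'(s)\,\tilde\psi(Z_i(s))\,ds$. This is the integral of $\tilde\omega$ against a single-layer potential with $C^1$ density, which is Lipschitz. Projecting $\tilde\omega$ onto the interfaces therefore costs $O(T\mathcal P)$.
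- The last two terms are $O(\mathcal P^{3/4}+\nu)$, by (12).

So $h$ solves (5) with a source of size $CT^{-12}$ in $H^{-3}$. The propagator bound gives
$$\|h(t)\|_{H^{-3}}\le CT^2\big(T^{-18}+T\cdot T^{-12}\big)\le CT^{-9}.\tag{13}$$

**The weighted area.** Now take $\Phi=\Theta$. The first term of (11) is $O(\mathcal P/T)$ by (10). The second is $\int\tilde v\cdot\nabla|\Theta|=0$, and the fourth is $O(\nu)$. We symmetrize the third, as in Schochet (1995), to
$$\frac12\iint\tilde\omega(z)\tilde\omega(z')\,\Xi(z,z'),\qquad\Xi=\big(\nabla\Theta(z)-\nabla\Theta(z')\big)\cdot\nabla^\perp G(z-z').$$
Since $|\Xi|\le CT$, the region where $|I|$ or $|I'|$ exceeds $1/T$ contributes $O(T^2\mathcal P^{3/2})$.

In the remaining region $\Theta=\sigma_iI$, so $|\Xi|\le C$ and $|\nabla\Xi|\le C/|z-z'|$. Replacing $z,z'$ by their projections $Z_i(s),Z_j(s')$ changes $\Xi$ by at most $C(|I|+|I'|)/|z-z'|$. By (12) this contributes $O(\mathcal P^{5/4})$.

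On the interfaces,
$$\Xi=-(\sigma_i\partial_s+\sigma_j\partial_{s'})\,G\big(Z_i(s)-Z_j(s')\big).$$
This function is smooth: for $i=j$ the singular part depends only on $s-s'$ and is annihilated. The projected integral is thus at most $C\|h\|_{H^{-3}}^2+CT\mathcal P^{3/2}$.

Collecting terms and using (13),
$$\dot{\mathcal P}\le C\Big(\frac{\mathcal P}T+\mathcal P^{5/4}+T^2\mathcal P^{3/2}+\|h\|_{H^{-3}}^2+\nu\Big)\le\frac CT\mathcal P+CT^{-18}.$$
Gronwall's inequality gives $\mathcal P\le CT^{-17}$. For large $T$ this improves the assumed bound, so by continuity we may take $t_1=T$. Then (12) gives $\|\tilde\omega\|_{L^1}\le CT^{-17/2}\le T^{-8}$, which proves (c). ∎

## 4 Conclusions and perspectives

Wavy states are exact late states of the Euler equation on the periodic square, and they occur for most small pairs of amplitudes. They never approach the stationary field which the statistical theories assign to their energy and vorticity distribution.

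Their persistence does not depend on ideal initial data. At fixed amplitude, a wavy state survives for a time $\nu^{-1/18}$, even if it starts with smoothed edges and a small amount of arbitrarily placed filaments. This gives a precise form to the metastability suggested by Segre and Kida.

Several questions remain open. The amplitudes treated here are small, and we have not shown that a violently mixing field falls into a wavy state. The exponent $1/18$ is not optimized and is far from the viscous time $1/\nu$. The proof uses the maximum principle, so it does not cover the hyperviscosity of the simulations. Finally, we do not know whether an open set of inviscid data remains wavy forever.

## Appendix: Estimates and frequency shifts

### A.1 The kernel

For $K=\sum K_{\ell,m}e^{i\ell\cdot\theta+imr}$, use the algebra norm
$$|K|_\rho=\sum|K_{\ell,m}|e^{\rho|\ell|}(1+|\ell|+|m|)^3.$$
We claim that, uniformly for $1/4\le\rho\le1$, the map $W\mapsto K_{ij}$ is holomorphic on a fixed ball of $\|\cdot\|_{\rho,4}$, and that
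$$|K_{ij}|_\rho\le C\big(\|\xi\|_{\rho,4}+\|\eta\|_{\rho,4}^2\big).\tag{14}$$

Let $(X,Y)=W_i(\theta)-W_j(\theta-r\mathbf1)$, which lies in the algebra. For $i\ne j$, expand the analytic function $G(r+X,\pi+Y)$ in powers of $X$ and $Y$. For $i=j$, do the same with the analytic function $G+\frac1{4\pi}\log(2\cosh y-2\cos x)$.

The logarithm then contributes to $K_{ii}$ the term
$$-\frac1{4\pi}\sum_\pm\log\Big(\cos\frac{X\pm iY}2+\cot\frac r2\,\sin\frac{X\pm iY}2\Big).$$
The function $\cot(r/2)(1-e^{-ikr})$ is a trigonometric polynomial of degree $|k|$, and the moduli of its coefficients sum to $2|k|$. Hence $\cot(r/2)(X\pm iY)$ lies in the algebra, with norm at most $C\|W\|_{\rho,4}$. This proves holomorphy. The bound (14) follows because $K$ vanishes at $W=0$ and is even in $\eta$.

The same argument works with the weight $e^{\rho(|\ell|+|m|)/2}$, which gives the bound on $P$ in Section 3.3.

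A term $K_{\ell,m}$ acts only on modes of $h$ with $k=m$. Therefore
$$\Big\|(1+|\partial|)^3\int K\,h(\theta-r\mathbf1)\,dr\Big\|_{\rho,0}\le C|K|_\rho\|h\|_{\rho,0}.\tag{15}$$
The flat kernel acts as a bounded Fourier multiplier. Thus $F$ is holomorphic from $\|\cdot\|_{\rho,4}$ to $\|\cdot\|_{\rho,0}$.

### A.2 Proof of the Proposition

We use a Newton scheme with an approximate inverse (Zehnder 1975) in a moving frame (de la Llave et al. 2005). Decompose $\delta W_i=\tau_i\,\partial Z_i+h_i\mathbf n_i$. We claim that
$$F_W(\tau\,\partial Z)=(D\tau)\,\partial Z+\tau\,\partial F,\qquad\det(\partial Z,F_W\delta W)=Lh+\det(\delta W,\partial F).\tag{16}$$
The first identity holds because (3) does not depend on the parametrization of the curves.

For the second, let $\dot Z=(U_i,0)+D_iW_i$ and $\Psi=\psi+\kappa_iy+\mu_i\cos(x-c_it)$. Then $F=\dot Z-\nabla^\perp\Psi(Z)$, and
$$\det(\partial Z,F)=\det(\partial Z,\dot Z)+\partial[\Psi(Z)].$$
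The variation of $\Psi(Z)$ is $-\det(\delta W,\dot Z-F)+\delta\psi(Z)$, where $\delta\psi=-2\sum_j\sigma_j\int G(\cdot-Z_j)h_j\,ds$. Varying both sides and using $\partial\dot Z=D\,\partial Z$ gives (16). The same computation for a general variation, with $F=0$, gives (5).

Suppose now that $1/2\le\rho\le1$ and $\|X-X^0\|_{\rho,4}\le\varepsilon^3$. We determine the correction from
$$(Lh)_i-\delta\mu_i(1+\partial\xi_i)\sin(\theta_i+\xi_i)=-\det(\partial Z_i,F_i)-\delta\kappa_i\,\partial\eta_i,\tag{17}$$
$$D_i\tau_i=\frac{\delta\kappa_i-F_i^x-[F_W(h\mathbf n)]_i^x}{1+\partial\xi_i}.\tag{18}$$
Here $h_i$ has the symmetry of $\eta_i$ and no $\cos\theta_i$ term, and $\tau_i$ has the symmetry of $\xi_i$.

Write the operator on the left of (17) as $\mathcal M_0+\mathcal R$, where $\mathcal M_0$ is its value at $W=0$. On $\mathcal C$, the inverse of $\mathcal M_0$ is bounded on the mode $\ell$ by $C(1+|k|)^2/(M\varepsilon^2)$. It is bounded by $C$ on the modes $\pm e_1,\pm e_2$.

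By (14) and (15), $(1+|\partial|)^2\mathcal R$ has norm at most $C\varepsilon^2$ in $\|\cdot\|_{\rho,0}$, with $C$ independent of $M$. For large $M$ we thus have $\|\mathcal M_0^{-1}\mathcal R\|\le1/2$, and a Neumann series solves (17).

The function $\partial\eta$ is $O(\varepsilon)$ on the modes $\pm e_1,\pm e_2$ and $O(\varepsilon^3)$ on the rest. So $h$ depends affinely on $\delta\kappa$, with coefficients $O(\varepsilon)$ in $\|\cdot\|_{\rho,0}$. Also,
$$\|F_W(h\mathbf n)\|_{1/4,0}\le C\|h\|_{1/2,0}.$$
Requiring the right side of (18) to have zero mean is therefore a $2\times2$ system for $\delta\kappa$, whose matrix is the identity plus $O(\varepsilon)$. We solve it, and then find $\tau$ by dividing by the first divisors in (6).

Each of these operations loses a fixed number of derivatives and a fixed power of $\varepsilon$. So do their difference quotients in the parameters, by the identity $B_1^{-1}-B_2^{-1}=B_1^{-1}(B_2-B_1)B_2^{-1}$. Cauchy estimates then give an absolute exponent $m$ such that
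$$\|\delta X\|_{\rho-\delta,4}\le C(\varepsilon\delta)^{-m}\|F\|_{\rho,0}.$$

By (16), the linear residual is
$$F+F_X\delta X=\tau\,\partial F+\det(h\mathbf n,\partial F)\,\mathbf n.$$
Both this residual and the Taylor remainder are quadratic in $\|F\|$. With widths $\rho_j=\frac12+2^{-j-1}$, the successive errors obey
$$\mathcal E_{j+1}\le C\varepsilon^{-2m}2^{2mj}\mathcal E_j^2.$$
Take $N=2m+4$. For small $\varepsilon$, induction gives $\mathcal E_j\le C\varepsilon^N2^{-2mj}$. The corrections sum to $O(\varepsilon^4)$, so the hypothesis on $X$ holds at every step, and the limit solves (4). ∎

### A.3 The frequency shifts

At $\hat p=\hat p_*(b)$ the approximate solution has $\kappa_i=O(\varepsilon^3)$ and $\mu_i=O(\varepsilon^4)$. Its graphs $f_i$ therefore satisfy the kinematic condition $\partial_tf_i=v^y-v^x\partial_xf_i$ up to $O(\varepsilon^4)$. Also, $U_i$ is the average of $v^x$ on interface $i$ up to $O(\varepsilon^3)$.

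Put $\delta_{ij}=f_i(x)-f_j(x-r)$ and $m_{ij}(r)=\partial_y^2G(r,y_i-y_j)$. Away from the origin, $\partial_y^2G=1/4\pi^2-\partial_x^2G$. Hence $m_{ij}$ acts as the multiplier $k^2G_k(y_i-y_j)$, with the value $1/2\pi$ at $k=0$. The singularity at $r=0$ is harmless, because $\delta_{ii}$ vanishes there.

Expanding (3), we find up to $O(\varepsilon^4)$
$$v^x=\sigma_i\frac\pi2+\sum_j\sigma_j\int m_{ij}\delta_{ij}^2\,dr,\qquad\partial_tf_i=(\text{linear terms})-\sigma_i\partial_x\frac{\delta H_4}{\delta f_i},\tag{19}$$
$$H_4=\frac1{24}\sum_{i,j}\sigma_i\sigma_j\iint m_{ij}\delta_{ij}^4\,dr\,dx.$$
The linear terms are given by $M_k$ at $p_0$. For a single front, the corresponding cubic equation appears in Hunter et al. (2022).

For $f_i=\operatorname{Re}(z_ie^{ix})$,
$$\frac{H_4}\pi=\frac{(|z_1|^2-|z_2|^2)^2}{16\pi}-\gamma_1(|z_1|^4+|z_2|^4)+\frac\beta8(|z_1|^2+|z_2|^2)\operatorname{Re}(z_1\bar z_2)-\frac{\operatorname{Re}(z_1^2\bar z_2^2)}{8\sinh2\pi},$$
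where $\gamma_1=(2\alpha-\coth2\pi)/16\approx0.06297$.

Insert $z_1=A_1-qA_2$ and $z_2=A_2-qA_1$, with $|A_j|=a_j$, and average over the relative phase. The result is $\bar H=-\gamma_SS^2-\gamma_\Delta\Delta^2$, where
$$2\gamma_S=\gamma_1(1+4q^2+q^4)+3\gamma_2,\qquad2\gamma_\Delta=\gamma_1(1-4q^2+q^4)-\gamma_2-\frac{(1-q^2)^2}{8\pi},$$
$$\gamma_2=\frac18\Big(\beta q(1+q^2)+\frac{q^2}{\sinh2\pi}\Big)\approx0.00084.$$
Thus $\gamma_S\approx0.03349$ and $\gamma_\Delta\approx0.01066$.

Project the mode $e_j$ of the second equation in (19) on the left null vector of $M_1-\sigma_jc_0$. This gives
$$c_j=\sigma_j\Big(c_0+\frac2{1-q^2}\frac{\partial\bar H}{\partial(a_j^2)}\Big),$$
that is,
$$\varpi=c_0-\frac{4\gamma_SS}{1-q^2}\approx c_0-0.1347\,S,\qquad\bar c=-\frac{4\gamma_\Delta\Delta}{1-q^2}\approx-0.0429\,\Delta.$$
Averaging the first equation in (19) gives
$$U_i=\sigma_i\Big[\frac\pi2-\Big(\frac{\alpha(1+q^2)}4+\frac{\beta q}2\Big)S\Big]-\frac{1-q^2}4\Big(\alpha-\frac1\pi\Big)\Delta\approx\sigma_i\Big(\frac\pi2-0.2557\,S\Big)-0.1703\,\Delta.$$
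These are the values in (7).

## References

- Abidi, H., Danchin, R. (2004). *Asymptot. Anal.* 38, 35.
- Berti, M., Hassainia, Z., Masmoudi, N. (2023). *Invent. Math.* 233, 1279.
- Constantin, P., Wu, J. (1995). *Nonlinearity* 8, 735.
- Crouseilles, N., Faou, E. (2013). *Asymptot. Anal.* 81, 31.
- de la Llave, R., González, A., Jorba, À., Villanueva, J. (2005). *Nonlinearity* 18, 855.
- Dolce, M., Drivas, T. D. (2022). arXiv:2204.03587.
- Dolce, M., Gallay, T. (2024). arXiv:2407.13562.
- Dritschel, D. G., Qi, W., Marston, J. B. (2015). arXiv:1506.01015.
- Feola, R., Franzoi, L., Montalto, R. (2026). arXiv:2604.09302.
- Franzoi, L., Hmidi, T., Montalto, R. (2026). arXiv:2607.07613.
- Franzoi, L., Roulley, E. (2026). arXiv:2605.25885.
- Gómez-Serrano, J., Ionescu, A. D., Park, J. (2023). Quasiperiodic solutions of the generalized SQG equation. Preprint.
- Hassainia, Z., Hmidi, T., Roulley, E. (2024). *Commun. Math. Phys.*; arXiv:2302.01311.
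- Hassainia, Z., Roulley, E. (2022). arXiv:2202.10053.
- Hunter, J. K., Moreno-Vasquez, R. C., Shu, J., Zhang, Q. (2022). *Asymptot. Anal.* 129, 141.
- Kuksin, S. B. (1993). *Nearly Integrable Infinite-Dimensional Hamiltonian Systems*. Lecture Notes in Math. 1556.
- Miller, J., Weichman, P. B., Cross, M. C. (1992). *Phys. Rev. A* 45, 2328.
- Morita, H. (2011). arXiv:1103.1140.
- Moser, J. (1967). *Math. Ann.* 169, 136.
- Nesterenko, Yu. V. (1996). *Sb. Math.* 187, 1319.
- Robert, R., Sommeria, J. (1991). *J. Fluid Mech.* 229, 291.
- Schochet, S. (1995). *Comm. Partial Differential Equations* 20, 1077.
- Segre, E., Kida, S. (1998). *Fluid Dyn. Res.* 23, 89; arXiv:chao-dyn/9709020.
- Shnirelman, A. (1993). *Russian J. Math. Phys.* 1, 105.
- Wan, Y. H., Pulvirenti, M. (1985). *Commun. Math. Phys.* 99, 435.
- Yin, Z., Montgomery, D. C., Clercx, H. J. H. (2003). *Phys. Fluids* 15, 1937.
- Zehnder, E. (1975). *Comm. Pure Appl. Math.* 28, 91.
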